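\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fD}{\mathfrak D}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
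\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\title[A Schottky theorem for hypersurfaces]
{A Schottky theorem for variations of Hodge structure of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D07, 14C34, 32G20}

\begin{document}
\maketitle

\begin{abstract}
We prove that the variation of Hodge structure of the universal hypersurface of dimension $n\ge2$ and degree $d\ge3$ can be recognized from a single tangent space, leaving aside eleven pairs $(n,d)$. If a polarized integral variation on a quasi-projective variety has, at one point, the infinitesimal variation defined by an Artinian complete intersection of $n+2$ forms of degree $d-1$, then this ring is a Jacobian ring and the variation comes, over $\Q$, from the universal hypersurface. The proof describes all germs of integral manifolds of Griffiths' system having such a tangent space. It also shows that germs of the period image of hypersurfaces are rigid.
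\end{abstract}

This paper takes up the question behind the following theorem of Allaud \cite{All}, which Allaud and Fernandez \cite{AF} later extended to other families.

\begin{thm}[Allaud]\label{thm:allaud}
For $n\ge3$ and $d\ge n+3$, there is a proper subvariety of the variety of integral elements of Griffiths' system which contains the infinitesimal variation of Hodge structure of every smooth hypersurface of dimension $n$ and degree $d$.
\end{thm}

This is a necessary condition for coming from hypersurfaces. The Schottky problem asks for a sufficient one, and we show that such a condition can be read on one tangent space.

Put $N=n+2$ and $S=\C[x_1,\dots,x_N]$. Let $W\subset S_{d-1}$ be spanned by a regular sequence of $N$ forms, and let $R=S/(W)$. Multiplication by $R_d$ on $\bigoplus_qR_{(q+1)d-N}$ is an integral element, and we say that the integral elements isomorphic to it are \emph{of type $W$}. If $W$ is the span $W_f$ of the partial derivatives of a smooth form $f$, this is the infinitesimal variation of the hypersurface $X_f$. We assume throughout that
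\begin{equation}\label{range}
\begin{gathered}
n=2,\ d\ge7,\qquad\text{or}\qquad n=3,\ d\ge6,\\
\text{or}\qquad n\ge4,\ d\ge4,\qquad\text{or}\qquad n\ge8,\ d=3 .
\end{gathered}
\end{equation}
This contains the range of Theorem \ref{thm:allaud}.

\begin{thm}\label{thm:global}
Let $\VV$ be a polarized integral variation of Hodge structure of weight $n$ on a smooth connected quasi-projective variety. Suppose that its infinitesimal variation at one point $o$ is of type $W$. Then $W=W_f$ for a smooth form $f$, and $\VV_{\Q,o}\simeq H^n_\prim(X_f,\Q)$ as Hodge structures. After a dominant base change, $\VV_\Q$ is the pull-back of the variation of the universal hypersurface by a dominant map.
\end{thm}

In particular, a general $W$ gives an integral element which occurs in no algebraic family of smooth projective varieties (Corollary \ref{cor:nongeom}).

Theorem \ref{thm:global} is false for germs, since every integral element $E$ at a Hodge filtration $F$ is tangent to the integral manifold $\exp(E)\cdot F$. The next theorem says that all the failures have symmetries, as this one does. Let $\check D$ be the compact dual of the period domain of $(H,Q)$. A \emph{symmetry} of $Z\subset\check D$ is an endomorphism of $H$ whose vector field on the flag variety is tangent to $Z$.

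\begin{thm}\label{thm:local}
Let $(Z,o)\subset\check D$ be a germ of integral manifold of Griffiths' system such that $T_oZ$ is of type $W$. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] $W=W_f$ for a smooth form $f$, and an isometry $H^n_\prim(X_f,\C)\to H$ carries the germ at $f$ of the period image of hypersurfaces onto $Z$.
\item[(ii)] $Z$ has a symmetry which is not a scalar.
\end{enumerate}
Suppose that for $0<s<N$ the space $W$ never contains $s$ independent forms in $s$ variables. Then in case \emph{(ii)} $Z$ is a germ of orbit of a commutative unipotent subgroup of $GL(H)$.
\end{thm}

It follows that every small horizontal deformation of a germ of the period image is obtained by moving the base point and translating (Corollary \ref{cor:rigid}).

Among the pairs with $n\ge2$ and $d\ge3$, condition \eqref{range} omits eleven. For eight of them the Hodge structure has level at most one, or is of the type of a K3 surface or of a Calabi--Yau threefold, and Griffiths' system is vacuous or reduces to a contact system. We leave open the other three: quintic surfaces, sextic surfaces and cubic sixfolds.

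The closest earlier results are the following. Carlson and Donagi \cite{CD} proved that hypersurface variations are maximal integral manifolds. Maximality does not give rigidity: Carlson and Toledo \cite{CT} found infinite-dimensional families of maximal integral manifolds tangent to a fixed element. The generic Torelli theorems of Donagi \cite{Don} and Voisin \cite{Voi} compare two variations which are both known to come from hypersurfaces. Mayer \cite{May} proved rigidity for certain variations of maximal dimension, and Robles \cite{Rob} characterized homogeneous variations over tube domains by their characteristic forms. We borrow Donagi's symmetrizers and Voisin's polynomial structures. From the rigidity theory of homogeneous varieties \cite{HY,LR} we borrow the idea of normalizing a frame order by order with the help of a cohomology computation. Here the model is not homogeneous, and the type of its tangent space changes from point to point.

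The proof runs as follows. We show that an integral manifold of type $W$ is determined by a linear map $g\mapsto\partial_g$ from $W$ to the constant vector fields, such that the operators $g+\partial_g$ commute. If this map is invertible, they are Dwork's operators $\partial_if+\partial_i$ \cite{Dw}, and we recover Griffiths' residues. If it is not, we construct a symmetry. Finally we show that a variation on a quasi-projective base has no such symmetry.

The first section fixes the notation. The second solves the linear equations which govern the problem, and the third applies them to integral manifolds. The last section proves Theorems \ref{thm:global} and \ref{thm:local}.

\section{Integral elements of complete intersection type, the residue map}

Let $W$ be as above. We write $I=(W)$, $R=S/I$, $\fm=(x_1,\dots,x_N)$ and
$$
A=\bigoplus_{m\equiv-N\ (\mathrm{mod}\ d)}S_m,\qquad M=A/(A\cap I).
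$$
The ring $R$ is Gorenstein with socle in degree $\sigma=N(d-2)$. Since $d\ge3$, we have $R_1=S_1$ and $\dim I_d=N^2$.

Let $a$ be the least integer $\ge2$ congruent to $-N$ modulo $d$, so that $a\le d+1$. We use \eqref{range} only through $d\ge3$ and
\begin{equation}\label{ineq}
\sigma\ge a+2d+1,\qquad \sigma\ge3d-1 .
\end{equation}
Both hold if $\sigma\ge3d+2$, that is, if $(n-1)(d-2)\ge8$. The remaining pairs in \eqref{range} are $(2,7)$, $(2,8)$, $(2,9)$, $(4,4)$, $(8,3)$. For these $(\sigma,a)$ equals $(20,3)$, $(24,4)$, $(28,5)$, $(12,2)$, $(10,2)$, and \eqref{ineq} holds again.

We index Hodge filtrations by polynomial degree, putting $H_m=F^{n-q}$ for $m=(q+1)d-N$. A holomorphic family of flags $H_\bullet(z)$ satisfies Griffiths' system if differentiation sends $H_m$ into $H_{m+d}$. Each tangent vector then gives an endomorphism of degree $d$ of $\gr H$, and these endomorphisms commute. Their set is the infinitesimal variation at $z$. An \emph{integral element} is a space of commuting endomorphisms of degree $d$ of $\gr H$. When $H$ is polarized, it is also required to consist of infinitesimal isometries. The polarization plays no role before Section \ref{sec:main}.

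\begin{defn}
An integral element $E$ is \emph{of type $W$} if a graded isomorphism $\gr H\simeq M$ carries $E$ onto the space of multiplications by $R_d$.
\end{defn}

Let $\cU\subset S_d$ be the set of smooth forms and $\HH$ the rational variation on $\cU$ with fibres $H^n_\prim(X_f,\Q)$. With $\Omega_0=\sum(-1)^ix_i\,dx_1\cdots\widehat{dx_i}\cdots dx_N$, define
$$
\Pi^f:A\to H^n_\prim(X_f,\C),\qquad \Pi^f(b)=(-1)^{k-1}(k-1)!\,\Res\frac{b\,\Omega_0}{f^k}\quad(b\in S_{kd-N}).
$$
By Griffiths \cite{Gri} (see also \cite{CG}), $\Pi^f$ maps $A_{\le m}$ onto $H_m$ and induces $M\simeq\gr H$ for $W=W_f$. The formula for reducing the order of the pole and differentiation under the residue give
\begin{equation}\label{residue}
\Pi^f(P\,\partial_if+\partial_iP)=0,\qquad \Pi^{f+u}(b)=\sum_{k\ge0}\frac{\Pi^f(u^kb)}{k!}.
\end{equation}
Here $P$ is any form with $P\,\partial_if\in A$, the element $u\in S_d$ is small, and the local system is trivialized near $f$.

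\section{Symmetrizers and Koszul cocycles of a complete intersection}\label{sec:alg}

In this section $W$ is fixed, and $\ell,\ell',\ell''$ denote linear forms. All the degree conditions needed to apply the first two lemmas follow from \eqref{ineq}. We display the ones that are tight or not immediate.

\begin{lem}\label{lem:ext}
Let $L$ be a graded $S$-module of finite length with $L_m=0$ for $m>k$. Then $\Ext^i_S(L,R)_e=0$ if $k+e+i(d-1)<\sigma$. In particular (Macaulay's theorem), if $r\in R_m$, $S_jr=0$ and $m+j\le\sigma$, then $r=0$.
\end{lem}

\begin{proof}
Since $R$ is self-dual, $\Ext^i_S(\C,R)_e$ is dual to $\Tor_i^S(\C,R)_{\sigma-e}$. By the Koszul resolution of $R$, this vanishes unless $\sigma-e=i(d-1)$. Now use a composition series of $L$. For the last assertion take $i=0$ and $L=S/\fm^j$.
\end{proof}

The next lemma is a form of the symmetrizer lemma \cite{Don,DG}.

\begin{lem}\label{lem:symm}
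Let $\psi:S_j\to R_m$ be linear, with $j\ge1$ and $m+d-1\le\sigma$. Then $\psi$ is the multiplication by an element of $R_{m-j}$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\ell\psi(\ell'b)=\ell'\psi(\ell b)$ for all $\ell,\ell'$ and all $b\in S_{j-1}$;
\item[(b)] $m+j+1\le\sigma$ and, with a fixed sign, $v\psi(u)=\pm u\psi(v)$ for all $u,v\in S_j$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), $\psi$ respects the relations of $\fm^j$, so it defines an $S$-linear map $\fm^j\to R$. This extends to $S$ because $\Ext^1_S(S/\fm^j,R)_{m-j}=0$. In case (b), the element $\ell\psi(\ell'b)-\ell'\psi(\ell b)$ is killed by $S_j$, so (a) holds.
\end{proof}

We now use three sets $t,y,x$ of $N$ variables. The symbol $[ty]$ stands for any minor $[ty]_{ij}=t_iy_j-t_jy_i$; different occurrences may denote different minors. These minors generate the ideal $\fd_{ty}$ of the polynomials which vanish when $t$ and $y$ are proportional. We define $\fd_{tx}$ and $\fd_{yx}$ in the same way, and $\fD$ is the ideal of $3\times3$ minors of $(t,y,x)$.

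\begin{lem}\label{lem:ideals}
We have
$$
\fd_{ty}\cap\fd_{tx}=\fd_{ty}\fd_{tx}+\fD,\qquad \fd_{ty}\cap\fd_{tx}\cap\fd_{yx}=\fd_{ty}\fd_{tx}\fd_{yx}+\fD .
$$
\end{lem}

\begin{proof}
The inclusions $\supset$ are clear. All these ideals are $GL_N$-stable, so it suffices to treat a highest weight vector $F$ of a left hand side. By the Cauchy formula its weight has at most three nonzero parts, and $F\in\fD$ if it has three \cite{DEP}. Otherwise $F$ involves only the first two coordinates of $t,y,x$. It is then divisible by the distinct irreducible polynomials $[ty]_{12}$ and $[tx]_{12}$, and in the second case also by $[yx]_{12}$.
\end{proof}

View $S_d\otimes S$ as the space of polynomials in $(t,x)$ of degree $d$ in $t$. It is a free $S$-module through $x$, graded by total degree, and linear maps on $S_d$ are extended $S$-linearly to it. Let $\Omega=\bigoplus S\,dx_i$ with $\deg dx_i=1$. Let $\fN$ and $\Omega'$ be the kernel and the image of
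$$
S_d\otimes S\to\Omega,\qquad u(t)p(x)\mapsto p\,du .
$$
A \emph{derivation of degree $k$} is an operator $\sum D_i\partial_i:S\to R$ with $D_i\in R_{k+1}$. Derivations vanish on $\fN$, and those of degree $<-1$ are zero.

\begin{lem}\label{lem:N}
\begin{enumerate}
\item[(a)] $\fN$ is generated by the elements $[tx][tx]w(t)$ with $w\in S_{d-2}$, and has a presentation in degrees $\le d+3$.
\item[(b)] Every $S$-linear map $\fN\to R$ of degree $\le0$ extends to $S_d\otimes S$.
\item[(c)] If $\lambda:S_d\to R_m$ vanishes on $\fN$ and $m\le d+3$, then $\lambda$ is the restriction of a derivation of degree $m-d$.
\item[(d)] A derivation of degree $\le4$ which vanishes on $S_d$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
The representation $S_d\otimes S_j$ is multiplicity free, with highest weight vectors $t_1^{d-i}x_1^{j-i}[tx]_{12}^i$. Such a vector is in $\fN$ exactly when $i\ge2$, which gives the generators. As $\Omega_{d+j}$ has only two irreducible summands, $L=\Omega/\Omega'$ vanishes in degrees $>d$. Hence $\Tor_1(\fN,\C)=\Tor_3(L,\C)$ lives in degrees $\le d+3$.

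The obstructions to (b), (c) and (d) lie in $\Ext^2(L,R)$, $\Ext^1(L,R)$ and $\Hom(L,R)$, in degrees at most $0$, $3$ and $4$ respectively. They vanish by Lemma \ref{lem:ext}, since $3d-2$, $2d+2$ and $d+4$ are less than $\sigma$.
\end{proof}

\begin{lem}\label{lem:der}
\begin{enumerate}
\item[(a)] Let $D$ be a derivation of degree $k\le4$ and $\beta\in R_k$. Let $j\ge0$ with $j+d+k\le\sigma$. If $Db+\beta b=0$ for all $b$ in $S_j$ and in $S_{j+d}$, then $D=0$ and $\beta=0$.
\item[(b)] Let $X_u$ be a derivation of degree $k\le0$, linear in $u\in S_d$. If $X_u(v)=\pm X_v(u)$ with a fixed sign, then $X=0$.
\item[(c)] Let $\tau:\bigwedge^2S_d\to R_j$, with $j\le d$, vanish on $\fN\times\fN$. Then $\tau(u,v)=X_u(v)-X_v(u)$ for derivations $X_u$ of degree $j-d$, linear in $u$. In particular $\tau=0$ if $j\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For $b\in S_j$ and $u\in S_d$ we get $bD(u)=0$. Apply Macaulay's theorem and Lemma \ref{lem:N}(d).

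(b) For a generator $\zeta$ of $\fN$, the derivation $X_\zeta$ vanishes on $S_d$, so it is zero. Thus $u\mapsto X_u(x_i)\in R_{k+1}$ vanishes on $\fN$. It is therefore a derivation of degree $k+1-d<-1$, hence zero.

(c) For $\zeta\in\fN$ of degree $\le d+3$, Lemma \ref{lem:N} gives a unique derivation $X_\zeta$ with $\tau(\zeta,v)=X_\zeta(v)$. By uniqueness and Lemma \ref{lem:N}(a), each $\zeta\mapsto X_\zeta(x_i)$ defines an $S$-linear map $\fN\to R$. Its degree is $j-2d+1\le0$, so it extends to $S_d\otimes S$. This defines $X_u$. The skew form $\tau(u,v)-X_u(v)+X_v(u)$ vanishes on $\fN\times S_d$, so it is a derivation in $u$ for each $v$. It is zero by (b).
\end{proof}

For a multiple $e$ of $d$, let $\cL^e$ be the space of linear maps $A\to M$ which raise degrees by $e$. For $Y\in\cL^e$ and $u\in S_d$ put $[Y,u](b)=Y(ub)-uY(b)$. If $e\le d$, multiplication embeds $R_e$ in $\cL^e$. We set
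$$
\fl^d=R_d,\qquad \fl^0=\mathfrak{gl}(S_1)\oplus\C,\qquad \fl^e=0\quad(e<0).
$$
Here $\fl^0$ is the space of operators $X+c$, with $X$ a linear vector field and $c$ a scalar. It embeds in $\cL^0$ by Lemma \ref{lem:der}(a), and $[X+c,u]=X(u)$.

For a linear map $\phi:S_d\to\cL^e$ put $\delta\phi(u,v)=[\phi_u,v]-[\phi_v,u]$. We call $\phi$ a \emph{cocycle} if $\delta\phi=0$. Maps $S_d\to R_e$ are cocycles, and so are the \emph{coboundaries} $u\mapsto[Y,u]$.

To compute with these, define
$$
\widehat Y\bigl(b(y)p(x)\bigr)=p\,Y(b),\qquad \widehat\phi\bigl(u(t)b(y)p(x)\bigr)=p\,\phi_u(b)\qquad(b\in A).
$$
Write $F^y$ and $F^x$ for the results of substituting $t=y$ and $t=x$ in $F$. If $\phi_u=[Y,u]$, then
\begin{equation}\label{hat1}
\widehat\phi(F)=\widehat Y(F^y-F^x).
\end{equation}
Let $F=\sum u_i(t)f_i(y,x)$ and $G=\sum v_j(t)g_j(y,x)$, with $u_i,v_j\in S_d$, be homogeneous in $y$, and let the $y$-degree of $FG$ be $\equiv a\pmod d$. By bilinearity, for every $\phi$,
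\begin{equation}\label{hat2}
\widehat\phi\bigl(F(G^y-G^x)-G(F^y-F^x)\bigr)=\sum_{i,j}\widehat{\delta\phi(u_i,v_j)}\,(f_ig_j).
\end{equation}

\begin{prop}\label{prop:H0}
Let $Y\in\cL^e$. The hypotheses below are for all $u,v\in S_d$.
\begin{enumerate}
\item[(a)] If $e\le d$ and $[Y,u]=0$, then $Y\in R_e$.
\item[(b)] If $e\le0$ and $[Y,u]\in R_{e+d}$, then $Y\in\fl^e$.
\item[(c)] If $e=-d$ and $[[Y,u],v]\in R_d$, then $Y=0$.
\end{enumerate}
\end{prop}

For $e=d$, part (a) says that elements of type $W$ are maximal, as in \cite{CD}.

\begin{proof}
(a) For $b\in S_{a-1}$, the element $\ell Y(\ell'b)-\ell'Y(\ell b)$ is killed by $S_{d-1}$, so it is zero. By Lemma \ref{lem:symm}, $Y$ agrees on $S_a$ with some $r\in R_e$. Then $Y=r$ in all degrees $\ge a$, and also on $S_{a-d}$ by Macaulay's theorem.

(b) Put $\lambda(u)=[Y,u]$ and apply \eqref{hat1} to $F=[ty][tx]w(t)b(y)$ with $b\in S_{a-1}$. We get $b\,\lambda([tx][tx]w(t))=0$. So $\lambda$ vanishes on $\fN$ and is a derivation $X$ of degree $e$. Apply (a) to $Y-X$.

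(c) By (b), $[Y,u]=X_u+c_u\in\fl^0$. The identity $[[Y,u],v]=[[Y,v],u]$ gives $X_u(v)=X_v(u)$, so $X=0$ by Lemma \ref{lem:der}(b). Now apply (b) to $Y$.
\end{proof}

\begin{prop}\label{prop:H1}
For $e\le d$, every cocycle $\phi:S_d\to\cL^e$ has the form $\phi_u=[Y,u]+\lambda(u)$ with $Y\in\cL^{e-d}$ and $\lambda:S_d\to R_e$ linear.
\end{prop}

\begin{proof}
Let $\cT$ be the $S$-module of polynomials of degree $d$ in $t$ and degree $a$ in $y$.

\emph{Step 1: $\widehat\phi$ vanishes on $\cT\cap\fd_{ty}\cap\fd_{tx}\cap\fd_{yx}$.} We treat the two kinds of generators given by Lemma \ref{lem:ideals}. In \eqref{hat2} take $F=[ty][tx]w(t)b(y)$ and $G=[ty]w'(t)$, with $w\in S_{d-2}$, $b\in S_{a-2}$, $w'\in S_{d-1}$. We find that $\widehat\phi(F\cdot[xy])\in R_{a+e+2}$ is killed by every $w'$. It is zero because $a+2d+1\le\sigma$.

Next let $\Delta$ be the $3\times3$ minor with indices $i,j,k$, and let $b\in S_{a-1}$. Put $\mu(w)=\widehat\phi(\Delta\,w(t)b(y))\in R_{a+e+1}$ for $w\in S_{d-1}$. In \eqref{hat2} take $F=w(t)t_j$ and $G=w(t)t_ky_ib(y)$, and sum over the cyclic permutations of $(i,j,k)$. The terms $FG^y-GF^y$ cancel, and the others give $w\mu(w)=0$. Polarizing, $w\mu(w')=-w'\mu(w)$. By Lemma \ref{lem:symm}(b), again with $a+2d+1\le\sigma$, we have $\mu(w)=w\mu_0$. Then $\mu_0$ is killed by all squares $w^2$, hence by $S_{2d-2}$, and $\mu_0=0$.

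\emph{Step 2: construction of $\lambda$.} The substitution $y=x$ maps $\cT$ to $S_d\otimes S$ with kernel $\cT\cap\fd_{yx}$. By Lemmas \ref{lem:ideals} and \ref{lem:N}(a), it maps $\cT\cap\fd_{ty}\cap\fd_{tx}$ onto $\fN_{\ge d+a+1}$. By Step 1, $\widehat\phi$ induces an $S$-linear map $\fN_{\ge d+a+1}\to R$ of degree $e-d\le0$. This extends to $\fN$ by Lemma \ref{lem:ext}, as $a+2d-1<\sigma$. It then extends to $S_d\otimes S$ by Lemma \ref{lem:N}(b), giving $\lambda:S_d\to R_e$. After subtracting $\lambda$ from $\phi$, we may assume that $\widehat\phi$ vanishes on $\cT\cap\fd_{ty}\cap\fd_{tx}$.

\emph{Step 3: construction of $Y$ on $S_a$ and $S_{a+d}$.} The substitution $t=x$ maps $\cT$ to the module $S_a\otimes S$ of polynomials in $(y,x)$, with kernel $\cT\cap\fd_{tx}$. It maps $\cT\cap\fd_{ty}$ onto the submodule $J$ of elements of $\fd_{yx}$ of degree $\ge d$ in $x$. So $\widehat\phi$ induces a map $J\to R$ of degree $e-d\le0$.

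The quotient $(S_a\otimes S)/J$ is an extension of $\fm^a$ by a module $L$ of finite length, which vanishes in degrees $>a+d-1$. In degree $e-d$, both $\Ext^1(L,R)$ and $\Ext^1(\fm^a,R)=\Ext^2(S/\fm^a,R)$ vanish, as $a+2d-2<\sigma$. So our map extends to $S_a\otimes S$. In other words, there is a linear map $Y$ on $S_a$ with $\widehat\phi(F)=-\widehat Y(F^x)$ for all $F\in\cT\cap\fd_{ty}$.

It follows that $u\otimes b\mapsto\phi_u(b)+uY(b)$ vanishes on the kernel of $S_d\otimes S_a\to S_{a+d}$. It therefore equals $Y(ub)$ for a suitable definition of $Y$ on $S_{a+d}$. After subtracting a coboundary, all the $\phi_u$ vanish on $S_a$.

\emph{Step 4: the other degrees.} Suppose that all the $\phi_u$ vanish on $S_a,S_{a+d},\dots,S_m$. Then $\phi_u(vb)=\phi_v(ub)$ for $b\in S_m$. Hence, for $w,w'\in S_{d-1}$ and $c\in S_{m-1}$,
$$
\phi_{\ell w}(\ell'\ell''w'c)=\phi_{\ell''w'}(\ell\ell'wc)=\phi_{\ell'w}(\ell\ell''w'c).
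$$
So $u\otimes b\mapsto\phi_u(b)$ vanishes on the kernel of $S_d\otimes S_{m+d}\to S_{m+2d}$. Subtracting the coboundary of a map supported on $S_{m+2d}$, we make the $\phi_u$ vanish on $S_{m+d}$ too. As $M$ is finite-dimensional, after finitely many steps they vanish in all degrees $\ge a$.

Only $S_{a-d}$ can remain. For $b\in S_{a-d}$ we now have $v\phi_u(b)=u\phi_v(b)$. By Lemma \ref{lem:symm}(b), $\phi_u(b)=-uY(b)$ for a linear map $Y$ on $S_{a-d}$, which is a coboundary.
\end{proof}

\begin{prop}\label{prop:H2}
Let $e\le0$, and let $\Gamma:S_d\to\cL^e$ be linear with $\delta\Gamma(u,v)\in\fl^{e+d}$ for all $u,v$. Then there are a unique $Y\in\cL^{e-d}$ and a unique linear map $\Lambda:S_d\to\fl^e$ such that $\Gamma_u=[Y,u]+\Lambda_u$.
\end{prop}

\begin{proof}
Uniqueness follows from Proposition \ref{prop:H0}(a) and (c). Put $\tau=\delta\Gamma$. In \eqref{hat2} take $F=[ty][tx]w(t)$ and $G=[ty][tx]w'(t)b(y)$, with $b$ in $S_{a-2}$ or $S_{a+d-2}$. The left hand side is zero. Let $\zeta,\zeta'$ be the generators of $\fN$ obtained from $F$ and $G/b(y)$ by putting $y=x$.

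If $e=0$, the right hand side is $b\,\tau(\zeta,\zeta')$. Taking $b\in S_{a-2}$, Macaulay's theorem shows that $\tau$ vanishes on $\fN\times\fN$. By Lemma \ref{lem:der}(c), $\tau=\delta X$ for some $X:S_d\to\mathfrak{gl}(S_1)$. Apply Proposition \ref{prop:H1} to $\Gamma-X$.

If $e=-d$, write $\tau=\sum_i\tau^i\partial_i+\tau^0$, where the $\tau^i$ have values in $R_1$ and $\tau^0$ in $\C$. The right hand side is $\sum_i\tau^i(\zeta,\zeta')\partial_ib+\beta b$, with $\beta\in R_4$ independent of $b$. By Lemma \ref{lem:der}(a) the $\tau^i$ vanish on $\fN\times\fN$, so they are zero by Lemma \ref{lem:der}(c). Then $\beta=\tau^0(\zeta,\zeta')$, and $\tau^0=0$ for the same reason.

So $\Gamma$ is a cocycle whenever $e<0$, and Proposition \ref{prop:H1} applies with $R_e=0$.
\end{proof}

\section{Integral manifolds tangent to an element of complete intersection type}

We first show that the complete intersection can be followed along an integral manifold. Fix a graded vector space $M'$ and a vector space $E$ with the dimensions of $M$ and $R_d$. Let $\mathcal A$ be the affine scheme of linear maps $\theta$ from $E$ to the endomorphisms of degree $d$ of $M'$, with commuting image.

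Following \cite{Voi}, a \emph{polynomial structure} is a triple $(W,\pi,\xi)$. Here $W$ is spanned by a regular sequence as before, $\pi:A\to M'$ is a graded surjection with kernel $A\cap I$, and $\xi:S_d\to E$ is a surjection with kernel $I_d$. These triples form a smooth variety $\mathcal C$. The formula $\theta(\xi u)\pi(b)=\pi(ub)$ defines a morphism $\mathcal C\to\mathcal A$. The group $\mathbf G=GL(S_1)\times\C^*$ acts on $A$, by substitution and scalar multiplication, and thus on the fibres of this morphism. Its Lie algebra is $\fl^0$.

\begin{prop}\label{prop:open}
The scheme $\mathcal A$ is smooth along the image of $\mathcal C$, and $\mathcal C\to\mathcal A$ is a submersion. Each fibre is a finite union of $\mathbf G$-orbits.
\end{prop}

The last assertion is a version of the rigidity of polynomial structures, which Voisin \cite[\S1.2]{Voi} proved for the Veronese subring of a generic Jacobian ring in a certain range of $(n,d)$.

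\begin{proof}
Use a point of $\mathcal C$ to identify $M'=M$ and $E=R_d$. A tangent vector at this point is a triple of linear maps $\nu:W\to R_{d-1}$, $Y\in\cL^0$, $\lambda:S_d\to R_d$ such that
\begin{equation}\label{tangent}
\lambda(g\ell)=-\nu(g)\ell,\qquad Y(gP)=-\nu(g)P\qquad(g\in W,\ gP\in A).
\end{equation}
Its image $\dot\theta$ is given by $\dot\theta(u)\circ\pi=[Y,u]-\lambda(u)$.

Let $\dot\theta$ be any Zariski tangent vector of $\mathcal A$. Then $\phi_u=\dot\theta(u)\circ\pi$ is a cocycle, so $\phi_u=[Y,u]-\lambda(u)$ by Proposition \ref{prop:H1}. For $w\in I_d$ we have $\phi_w=0$, that is, $Y(wb)=\lambda(w)b$. Taking $w=g\ell$ and $b=\ell'c$ with $c\in S_{a-1}$, we deduce $\ell'\lambda(g\ell)=\ell\lambda(g\ell')$. So $\lambda(g\ell)=-\nu(g)\ell$ for some $\nu$, by Lemma \ref{lem:symm}. This gives \eqref{tangent} when $\deg P\ge1$. If $g\in A$, then $\phi_u(g)=0$ gives $uY(g)=Y(ug)=-\nu(g)u$, and the case $P=1$ follows.

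Thus the differential maps onto the Zariski tangent space. Since $\mathcal C$ is smooth, this proves the first sentence. If $\dot\theta=0$, then $Y\in\fl^0$ by Proposition \ref{prop:H0}(b), and $Y$ determines $\lambda$ and $\nu$. Hence every $\mathbf G$-orbit is open in its fibre.
\end{proof}

Now let $(Z,o)$ be a germ of integral manifold in the flag variety of $H$, with $T_oZ$ of type $W$. We represent it by a small ball on which the filtration splits holomorphically. Trivializing $TZ$ and $\gr H$ gives a map $Z\to\mathcal A$, which lifts to $\mathcal C$ by Proposition \ref{prop:open}. We obtain holomorphic families $W_z$ and $\pi_z:A\to\gr H(z)$ with $W_o=W$. We also obtain vector fields $\xi_u$ on $Z$, linear in $u\in S_d$. They span $TZ$, and $\xi_u(z)$ acts on $\gr H(z)$ as multiplication by $u$.

A map $A\to H$ has \emph{order $\le e$} at $z$ if it sends each $S_m$ into $H_{m+e}(z)$. It then has a \emph{leading term} in the space $\cL^e$ attached to $W_z$.

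\begin{prop}\label{prop:normal}
There are holomorphic families $\Pi_z:A\to H$ of order $\le0$ with leading term $\pi_z$, and $\Lambda(z):S_d\to\fl^0$, such that
\begin{equation}\label{normal}
\xi_u\bigl(\Pi(b)\bigr)=\Pi(ub+\Lambda_ub)\qquad(u\in S_d,\ b\in A).
\end{equation}
\end{prop}

\begin{proof}
Start with any lift $\Pi$ of $\pi$ and with $\Lambda=0$. Put $\omega_u=u+\Lambda_u$ and $\cD_u(b)=\xi_u(\Pi b)-\Pi(\omega_ub)$. At the start all the $\cD_u$ have order $\le0$. Suppose that they have order $\le e\le0$ everywhere, with leading terms $\Gamma_u$. We show how to lower the order.

Write $[\xi_v,\xi_u]=\xi_h$ with $h:Z\to S_d$ holomorphic. Applying both sides to $\Pi b$ gives
$$
\Pi(Kb)=\cD_u(\omega_vb)-\xi_v(\cD_ub)-\cD_v(\omega_ub)+\xi_u(\cD_vb)+\cD_hb,
$$
where $K=\xi_v\omega_u-\xi_u\omega_v+[\omega_v,\omega_u]-\omega_h$ has values in $S_d\oplus\fl^0$. So $\Pi K$ has order $\le e+d$ and leading term $\delta\Gamma(u,v)$.

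We claim that $\delta\Gamma(u,v)\in\fl^{e+d}$ at each point $z$. Let $w$ be the component of $K(z)$ in $S_d$. If $e=0$, the leading term is multiplication by $w$, as claimed. If $e<0$, this multiplication is zero on $M$, so $w\in I_d$ and $\xi_w(z)=0$. Therefore, at $z$,
$$
\Pi(K-\omega_w)=\Pi K+\cD_w,\qquad K-\omega_w\in\fl^0 .
$$
The right hand side has order $\le e+d$ and leading term $\delta\Gamma(u,v)$. If $e=-d$, that term is $K-\omega_w$. If $e<-d$, then $K-\omega_w$ maps to zero in $\cL^0$, so it is zero, and $\delta\Gamma(u,v)=0$. This proves the claim.

By Proposition \ref{prop:H2}, $\Gamma_u=[Y,u]+\Lambda'_u$ at each point. The map $(Y,\Lambda')\mapsto\Gamma$ is a fibrewise injective morphism of holomorphic vector bundles, so $Y$ and $\Lambda'$ are holomorphic. Add $\Lambda'$ to $\Lambda$, and add to $\Pi$ a map of order $\le e-d$ with leading term $Y$. This changes the leading term of $\cD_u$ by $-[Y,u]-\Lambda'_u$. So the new $\cD_u$ have order $\le e-d$.

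Only the first step changes $\Lambda$. Since $H_m=0$ for $m<0$, only finitely many steps change $\Pi$ on a given $S_m$. The limit satisfies \eqref{normal}.
\end{proof}

\begin{prop}\label{prop:class}
There is a linear map $g\mapsto\partial_g$ from $W$ to the constant vector fields such that
\begin{equation}\label{commute}
\partial_g\,g'=\partial_{g'}\,g\qquad(g,g'\in W),
\end{equation}
with the following properties.
\begin{enumerate}
\item[(a)] The kernel of the surjection $\Pi_o:A\to H$ is the span $\cK$ of the elements $gP+\partial_gP$, for $g\in W$ and $gP\in A$.
\item[(b)] For small $u\in S_d$ the series $\Pi^u(b)=\sum_k\Pi_o(u^kb)/k!$ converge, and $\kappa:u\mapsto\bigl(\Pi^u(A_{\le m})\bigr)_m$ is a submersion of $(S_d,0)$ onto $(Z,o)$.
\end{enumerate}
In particular $(W,\partial)$ determines the germ $Z$ up to $GL(H)$.
\end{prop}

\begin{proof}
(b) For $\gamma\in\mathbf G$ let $\gamma_1$ be its component in $GL(S_1)$, so that $\gamma(ub)=\gamma_1(u)\gamma(b)$. For small $u$, solve on $Z\times\mathbf G$, for $|s|<2$, the differential equations
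$$
\frac{dz}{ds}=\xi_{\gamma_1u}(z),\qquad\frac{d\gamma}{ds}=-\Lambda_{\gamma_1u}(z)\,\gamma,\qquad z(0)=o,\quad\gamma(0)=1 .
$$
By \eqref{normal}, the functions $p_b(s)=\Pi_{z(s)}(\gamma(s)b)$ satisfy $p_b'=p_{ub}$. Taylor's formula gives $p_b(1)=\Pi^u(b)$. Since $\gamma$ preserves degrees, $\kappa(u)=z(1)$. The differential of $u\mapsto z(1)$ at $0$ is $u\mapsto\xi_u(o)$, which is onto.

(a) We work at $o$. The component of highest degree of any element of $\ker\Pi_o$ lies in $I$. For $w\in I_d$ we have $\xi_w(o)=0$, so \eqref{normal} gives $\Pi_o(wb+\Lambda_wb)=0$. Fix $g\in W$ and write $\Lambda_{g\ell}=X_\ell+c_\ell$. Compare the choices $(w,b)=(g\ell,\ell'p)$ and $(g\ell',\ell p)$. We find, in $R$,
$$
(\ell'X_\ell-\ell X_{\ell'})(p)+(X_\ell\ell'-X_{\ell'}\ell+c_\ell\ell'-c_{\ell'}\ell)\,p=0
$$
for all $p$ in $S_{a-1}$ and in $S_{a+d-1}$. By Lemma \ref{lem:der}(a), both brackets vanish. From the first bracket and Lemma \ref{lem:symm}, $X_\ell=\ell\,\partial_g$ for a unique constant vector field $\partial_g$, which is linear in $g$. The second bracket then gives $c_\ell=\partial_g\ell$.

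Thus $\Lambda_{g\ell}(b)=\partial_g(\ell b)$, and $\Pi_o$ kills $gP+\partial_gP$ when $\deg P\ge1$. If $g\in A$, then $\Pi_o(g)\in H_{-1}=0$. So $\cK\subset\ker\Pi_o$. Conversely, the degree of an element of $\ker\Pi_o$ can always be lowered by subtracting an element of $\cK$. Hence $\cK=\ker\Pi_o$.

Finally, for $P\in S_{a+2}$ the form $[g+\partial_g,g'+\partial_{g'}]P=(\partial_gg'-\partial_{g'}g)P$ lies in $\cK$, hence in $I$. Macaulay's theorem gives $\partial_gg'-\partial_{g'}g\in I_{d-2}=0$.
\end{proof}

\begin{prop}\label{prop:alt}
Let $r$ be the rank of $g\mapsto\partial_g$.
\begin{enumerate}
\item[(a)] If $r=N$, then $W=W_f$ for a smooth form $f$, and a linear isomorphism $H^n_\prim(X_f,\C)\to H$ carries the germ at $f$ of the period image onto $Z$.
\item[(b)] If $r<N$, then $Z$ has a symmetry which is not a scalar.
\item[(c)] If $0<r<N$, then $W$ contains $N-r$ independent forms in $N-r$ variables. If $r=0$, then $H\simeq M$ and $Z$ is the germ of $\exp(R_d)\cdot o$.
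\end{enumerate}
\end{prop}

\begin{proof}
Choose coordinates and a basis $(g_i)$ of $W$ such that $\partial_{g_i}=\partial_i$ for $i\le r$ and $\partial_{g_j}=0$ for $j>r$. By \eqref{commute}, there is $f\in S_d$ with $g_i=\partial_if$ for $i\le r$, and the $g_j$ with $j>r$ involve only $x_{r+1},\dots,x_N$. If $r=0$, then $\cK=A\cap I$. This gives (c).

If $r=N$, then $W=W_f$, so $f$ is smooth. By \eqref{residue}, $\Pi^f$ induces a surjection from $A/\cK\simeq H$ to $H^n_\prim(X_f,\C)$. It is bijective, as both spaces have dimension $\dim M$. Comparing \eqref{residue} with Proposition \ref{prop:class}(b) gives (a).

Let $r<N$, and put $\epsilon=\sum_{j>r}x_j\partial_j$ and $\mathcal E=\epsilon+\epsilon(f)$. The operator $\mathcal E$ commutes with $g_i+\partial_i$ for $i\le r$, and $[\mathcal E,g_j]=(d-1)g_j$ for $j>r$. So it preserves $\cK$ and acts on $H$. Applying it term by term to the series, we get
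$$
\mathcal E\,\Pi^u(b)=\Pi^u(\epsilon b)+\Pi^u(vb),\qquad v=\epsilon(f+u)\in S_d .
$$
The first term lies in the same step of the flag $\kappa(u)$ as $\Pi^u(b)$. The second is the derivative of $\Pi^u(b)$ in the direction $v$. So the vector field of $\mathcal E$ at $\kappa(u)$ is $d\kappa_u(v)$, and $\mathcal E$ is a symmetry.

Suppose that $\mathcal E$ is a scalar $c$ on $H$. Then $(\epsilon+\epsilon(f)-c)b\in\cK$ for all $b\in A$. The components of highest degree show that $\epsilon(f)\in I_d$, say $\epsilon(f)=\sum g_i\ell_i$. Subtracting $\sum(g_i+\partial_{g_i})(\ell_ib)$, we see that $\epsilon b-cb-\sum\partial_{g_i}(\ell_ib)\in I$ for every homogeneous $b\in A$. As $\fl^0$ embeds in $\cL^0$, this forces $\epsilon=\sum_{i\le r}\ell_i\partial_i$. That is false, since $\epsilon x_N=x_N$.
\end{proof}

\section{The Schottky theorem for variations of hypersurfaces}\label{sec:main}

We use the following facts about a polarized integral variation on a smooth quasi-projective variety.
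\begin{itemize}
\item Its Hodge bundles and its connection are algebraic \cite[4.13]{Sch}.
\item Its monodromy invariants form a constant rational sub-Hodge structure \cite[7.22]{Sch}.
\item As a complex variation it is a sum $\bigoplus\mathbb W_i\otimes U_i$. The $\mathbb W_i$ are polarized complex variations whose local systems are irreducible and pairwise non-isomorphic, and the $U_i$ are constant complex Hodge structures \cite[1.13]{Del}.
\end{itemize}

\begin{prop}\label{prop:nosym}
Let $\VV$ be a polarized integral variation on a smooth connected quasi-projective variety $B$, whose infinitesimal variation $E$ at $o$ is of type $W$. Then the period map has constant rank near $o$, and the only symmetries of its image germ $Z$ are the scalars.
\end{prop}

\begin{proof}
Let $k=\dim E$. If the rank were $>k$ at points tending to $o$, a limit would give a space of commuting endomorphisms of degree $d$ strictly containing $E$. This contradicts Proposition \ref{prop:H0}(a). So the rank is $k$ near $o$, and $k$ is the generic rank on $B$.

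Let $\fs\subset\End(H)$ be the space of symmetries of $Z$, and $\mathcal P$ the period map on the universal cover of $B$. An endomorphism belongs to $\fs$ if and only if the exterior product of its vector field with $\bigwedge^kd\mathcal P$ vanishes near $o$. It then vanishes everywhere. Hence $\fs$ is stable under monodromy.

Decompose $\End(\VV_\C)=\bigoplus\mathbb W_i\otimes U_i$ as above. Then $\fs=\bigoplus\mathbb W_i\otimes U_i'$ for subspaces $U_i'\subset U_i$. Replace each $U_i'$ by its associated graded space for the Hodge filtration, viewed inside $U_i$. This gives a complex subvariation $\fs'$ of the same rank, whose Hodge components at $o$ are the graded pieces of $\fs$.

Write $\fs'^{\,e}$ for the component which raises degrees by $e$ on $\gr H\simeq M$. By the definition of a symmetry, $\fs'^{\,e}=0$ for $e>d$ and $\fs'^{\,d}\subset E$. Being a subvariation, $\fs'$ is stable under brackets with the elements $u\in E$ and with their adjoints $u^*$ for the Hodge metric.

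Proposition \ref{prop:H0}(c) shows that $\fs'^{\,-d}=0$. By Proposition \ref{prop:H0}(a) and descending induction, $\fs'^{\,e}=0$ for all $e<0$. Now let $u\in\fs'^{\,d}$ and $h=[u^*,u]$. Then $[h,u^*]\in\fs'^{\,-d}=0$, so $\tr(h^2)=\tr([h,u^*]u)=0$. As $h$ is Hermitian, $h=0$. So $u$ is normal and nilpotent, hence zero. Therefore $\fs'=\fs'^{\,0}$ commutes with $E$ and consists of scalars. Thus $\dim\fs=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Proposition \ref{prop:nosym} applies to the universal hypersurface at every point of $\cU$. So germs of the period image have only scalar symmetries, and (i) and (ii) exclude each other. The rest is Proposition \ref{prop:alt}, once we check that the isomorphism $\varphi$ of part (a) can be taken to be an isometry.

Let $Q_f$ be the polarization of $H^n_\prim(X_f)$, and write $\varphi^*Q=Q_f(\alpha\,\cdot,\cdot)$. For both forms the orthogonal of $F^p$ is $F^{n-p+1}$, at every point of the germ. So $\alpha$ preserves all these flags. It is thus a symmetry, hence a scalar, and we can rescale $\varphi$.
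\end{proof}

\begin{rem*}
For $W=W_f$, the last hypothesis of Theorem \ref{thm:local} holds unless $f$ is a sum of two forms in disjoint sets of variables. Indeed, if it fails, there are spaces of constant vector fields of dimensions $s$ and $N-s$ with $\partial\partial'f=0$ for $\partial$ in the first and $\partial'$ in the second. They are complementary, because $\partial^2f=0$ with $\partial\ne0$ would make $X_f$ singular.
\end{rem*}

We can now prove Theorem \ref{thm:global}, in the following precise form.

\begin{thm}
Let $\VV$ be a polarized integral variation of weight $n$ on a smooth connected quasi-projective variety $B$, whose infinitesimal variation at $o$ is of type $W$. Then $W=W_f$ for some $f\in\cU$, and the following hold.
\begin{enumerate}
\item[(a)] There is a germ of holomorphic map $(B,o)\to(\cU,f)$, transverse to the $GL_N$-orbit of $f$, by which $\HH$ pulls back to $\VV_\Q$. In particular $\VV_{\Q,o}\simeq H^n_\prim(X_f,\Q)$.
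\item[(b)] There is a smooth irreducible variety $B'$, with dominant morphisms to $B$ and to $\cU$, on which $\VV_\Q$ and $\HH$ become isomorphic variations of Hodge structure.
\end{enumerate}
\end{thm}

\begin{proof}
By Proposition \ref{prop:nosym} and Theorem \ref{thm:local}, $W=W_f$, and a complex isometry $\varphi$ carries the germ at $f$ of the period image onto the germ $Z$ defined by $\VV$. Both $(B,o)$ and $(\cU,f)$ map submersively onto $Z$. Their fibre product $C'$ is a manifold of dimension $\dim B+N^2$, and $\varphi$ is a flat filtered isomorphism $\HH_\C\to\VV_\C$ over it. We must show that a nonzero multiple of $\varphi$ is rational.

Let $C\subset B\times\cU$ be the set of $(z,f')$ such that the infinitesimal variation of $\VV$ at $z$ is of type $W_{f'}$. It is constructible and contains $C'$. For fixed $z$, the spaces $W_{f'}$ which occur lie in finitely many $GL_N$-orbits, by Proposition \ref{prop:open}. Two smooth forms with the same Jacobian ideal are $GL_N$-equivalent \cite[Proposition 1.1]{Don}. So the fibres of $C\to B$ have dimension $\le N^2$, and $\dim\overline C=\dim C'$.

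Hence some irreducible component of $\overline C$ has a smooth locus $B_1$ which shares a nonempty open set with $C'$. The variety $B_1$ dominates $B$ and $\cU$. On its universal cover, consider the flat maps $\HH_\C\to\VV_\C$ which preserve the Hodge filtrations. They form a space which is stable under monodromy, and which contains $\varphi$ by analytic continuation. If $\varphi'$ is in this space, then $\varphi^{-1}\varphi'$ is a symmetry of a germ of the period image, so it is a scalar. Thus monodromy acts on $\varphi$ by a character. Its values are $\pm1$, because $\varphi$ is an isometry. Let $B'\to B_1$ be the connected \'etale cover of degree $\le2$ which trivializes it.

The invariants of $\Hom(\HH,\VV_\Q)$ over $B'$ form a rational Hodge structure of weight $0$. We have just seen that its $F^0$ is $\C\varphi$. Its $F^1$ is zero, since $\varphi$ is a filtered isomorphism. By Hodge symmetry it is of type $(0,0)$ and of dimension one. So a nonzero multiple of $\varphi$ is rational, which proves (b). The same multiple is an isomorphism of rational variations over all of $C'$, and a local section of $C'\to B$ through $(o,f)$ gives (a).
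\end{proof}

The first corollary returns to the setting of Theorem \ref{thm:allaud}. Every $W$ gives an integral element of the polarized system, since multiplication by $R_d$ is an infinitesimal isometry for the socle pairing on $M$, taken with alternating signs.

\begin{cor}\label{cor:nongeom}
The integral elements which are of type $W$ for some $W$ form an open subset of the variety of integral elements of dimension $\dim R_d$. Type $W$ occurs at some point of a polarized integral variation on a smooth quasi-projective variety if and only if $W=W_f$ for a smooth form $f$. For general $W$ it therefore never occurs.
\end{cor}

\begin{proof}
Openness follows from Proposition \ref{prop:open}, and the equivalence from Theorem \ref{thm:global}. The spaces $W_f$ depend on at most $\dim S_d-1$ parameters, while $W$ depends on $N\dim S_{d-1}-N^2$. The second number is larger, because for $N\ge4$ and $d\ge3$
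$$
N\dim S_{d-1}-\dim S_d=(d-1)\binom{N+d-2}{d}\ge2\binom{N+1}{3}\ge N^2 .\qedhere
$$
\end{proof}

\begin{cor}\label{cor:rigid}
Let $\iota_s$ be a continuous family of horizontal holomorphic embeddings of a ball in $\check D$, such that $\iota_0$ parametrizes an open piece of the period image of hypersurfaces. For small $s$, the germ of $\iota_s$ at the centre is the translate of a germ of this period image by an element of $\operatorname{Aut}(H,Q)$.
\end{cor}

\begin{proof}
By Proposition \ref{prop:open}, the tangent space at the centre is of type $W_s$ for some $W_s$. By analytic continuation, the symmetries of the germ are the endomorphisms whose vector field is tangent to the image of $\iota_s$ at every point of the ball. For $s=0$ they are the scalars, and finitely many points of the ball suffice to force this. The linear conditions at these points vary continuously with $s$, so they still force it for small $s$. We are therefore in case (i) of Theorem \ref{thm:local}.
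\end{proof}

\end{document}
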